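\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Problem}[theorem]{Problem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[The endpoint Hardy uncertainty principle]{The sharp Hardy uncertainty principle and its endpoint for Schr\"odinger evolutions on negatively curved manifolds}
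\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Schr\"odinger equation on hyperbolic space $\mathbb H^n$, $n\ge2$, with a bounded, complex-valued, time-independent potential. We prove that the conditions $e^{\alpha\rho^2}u(0)\in L^2$ and $e^{\beta\rho^2}u(T)\in L^2$ force $u\equiv0$ if and only if $16\alpha\beta T^2\ge1$. For $T=1$ and $\alpha=\beta=\gamma$, this replaces the condition $\gamma>\frac12$ of Miao, Song and Zhou by the optimal $\gamma\ge\frac14$. The same result holds on $\R^n$, on asymptotically hyperbolic Cartan--Hadamard manifolds, and on the universal cover of every compact manifold of negative curvature. The case of equality appears to be new even on $\R^n$, where it is known to fail for time-dependent potentials. We also find the exact thresholds for the heat and Ginzburg--Landau flows. The proof rests on a Carleman estimate for the wave operator outside a light cone, which produces entire families of eigenfunctions that take the place of plane waves.
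\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Cartan--Hadamard manifold of dimension $n\ge2$. Fix $o\in M$ and put $\rho=d(\cdot,o)$. This paper is about the Cauchy problem
\begin{equation}\label{eq:S}
\begin{cases}
i\partial_tu+\Delta_gu-V(x)u=0,&(x,t)\in M\times[0,T],\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
with $V\in L^\infty(M;\C)$. A solution always means a distributional solution in $C([0,T],L^2(M))$. We ask for which $\alpha,\beta>0$ a nonzero solution can satisfy
\begin{equation}\label{eq:decay}
e^{\alpha\rho^2}u(\cdot,0)\in L^2(M),\qquad e^{\beta\rho^2}u(\cdot,T)\in L^2(M).
\end{equation}

For the free Euclidean equation, the answer is the $L^2$ form of Hardy's theorem \cite{Hardy,CP}; see the survey \cite{FM}.

\begin{theorem}[Hardy's uncertainty principle]
Let $M=\R^n$ and $V=0$. Then \eqref{eq:decay} forces $u\equiv0$ if and only if $16\alpha\beta T^2\ge1$.
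\end{theorem}

Escauriaza, Kenig, Ponce and Vega brought potentials into the problem by means of logarithmic convexity. They first reached $\alpha\beta T^2>\frac14$ in \cite{EKPV08}, and later the sharp constant. For time-independent potentials, their result reads as follows.

\begin{theorem}[\cite{EKPV10}]\label{thm:EKPV}
Let $M=\R^n$ and let $V$ be bounded and real. If $16\alpha\beta T^2>1$, then \eqref{eq:decay} forces $u\equiv0$.
\end{theorem}

Their method also covers a class of time-dependent potentials, and in that class the endpoint $16\alpha\beta T^2=1$ is false. A counterexample with a complex potential is given in \cite{EKPV10}, and one with a real electromagnetic potential in \cite{CF}. Fu and Sun \cite{FS} recently found one with a smooth, real, compactly supported scalar potential. All these potentials depend on time. We know of no endpoint result for general time-independent potentials.

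On curved spaces, the free equation can be treated by harmonic analysis. Pasquale and Sundari \cite{PS} obtained the constant $\frac1{16}$ on noncompact symmetric spaces, and Brammen \cite{Br} studied harmonic manifolds. The work closest to ours is that of Miao, Song and Zhou \cite{MSZ}, who allow a bounded potential and take $T=1$. On $\mathbb H^n$ they prove uniqueness for $\alpha=\beta>\frac12$, for both the Schr\"odinger and the heat equation. On asymptotically hyperbolic manifolds they prove it for the Schr\"odinger equation with the stronger weight $e^{\sigma\rho^2\log\rho}$. For a class of variable-coefficient operators on $\R^n$, a threshold slightly above $\frac12$ is obtained in \cite{FSWZZ}. These results leave two questions.

\begin{Problem}
Does negative curvature change Hardy's constant in the presence of a potential? Does uniqueness hold at the endpoint when the potential is independent of time?
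\end{Problem}

We show that the constant does not change and that the endpoint holds.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $M=\mathbb H^n$ or $M=\R^n$, $n\ge2$. Let $V\in L^\infty(M;\C)$ and $\alpha,\beta,T>0$. The only solution of \eqref{eq:S} satisfying \eqref{eq:decay} is $u\equiv0$ if and only if
\[
16\alpha\beta T^2\ge1.
\]
\end{theorem}

Thus the threshold is the same for every bounded potential. We turn next to the heat equation
\begin{equation}\label{eq:heat}
\partial_tu=\Delta_gu-V(x)u,\qquad (x,t)\in M\times[0,T].
\end{equation}

\begin{theorem}\label{thm2}
Let $M,V,\alpha,\beta,T$ be as in Theorem \ref{thm1}. The only solution of \eqref{eq:heat} satisfying \eqref{eq:decay} is $u\equiv0$ if and only if $4\beta T\ge1$. If $4\beta T>1$, the condition at time $0$ can be dropped.
\end{theorem}

On $\R^n$, the uniqueness part of Theorem \ref{thm2} is contained in \cite{EKPV16}.

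Our proofs use no symmetry of $M$. Define $\Theta>0$ by $\dd{\rm Vol}=\Theta\,\dd x$ in normal coordinates at $o$.

\begin{assumption}\label{assum}
$(M,g)$ is a Cartan--Hadamard manifold of dimension $n\ge2$, and at least one of the following holds:
\begin{enumerate}
\item[(A)] $\Delta_g^2(\rho^2)$ is bounded from above;
\item[(B)] $W:=\Theta^{1/2}\Delta_g(\Theta^{-1/2})$ is bounded.
\end{enumerate}
\end{assumption}

\begin{example}\label{ex}
Condition {\rm(A)} is the bound given in \cite[Proposition 2.1]{MSZ} for the asymptotically hyperbolic metrics of that paper. In Appendix \ref{app} we check {\rm(B)} for the following Cartan--Hadamard manifolds.
\begin{enumerate}
\item $\R^n$, $\mathbb H^n$, and metrics $\dd\rho^2+\sinh^2\!\rho\,(g_{\mathbb S^{n-1}}+\Lambda)$ such that, as $\rho\to\infty$, $\Lambda$ tends to zero uniformly and its radial and angular derivatives of order at most two stay bounded.
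\item Manifolds with sectional curvature at most $-a^2<0$ whose curvature tensor is bounded together with its first two covariant derivatives. These include the universal covers of all compact manifolds of negative curvature.
\end{enumerate}
\end{example}

The next theorem treats all complex times at once. We write $\langle\rho\rangle=(1+\rho^2)^{1/2}$.

\begin{theorem}\label{thm3}
Under Assumption \ref{assum}, Theorems \ref{thm1} and \ref{thm2} hold on $M$. More generally, let $V\in L^\infty(M;\C)$, $H=-\Delta_g+V$, $\re\tau\ge0$ and $\alpha,\beta>0$, and consider the condition
\begin{equation}\label{eq:cond}
16\alpha\beta|\tau|^2+4(\beta-\alpha)\re\tau\ge1.
\end{equation}
\begin{enumerate}
\item[(i)] If \eqref{eq:cond} holds, and both $\langle\rho\rangle^{-1/2}e^{\alpha\rho^2}u_0$ and $\langle\rho\rangle^{-1/2}e^{\beta\rho^2}e^{-\tau H}u_0$ lie in $L^2(M)$, then $u_0=0$.
\item[(ii)] If \eqref{eq:cond} fails, there is $u_0\ne0$ such that $e^{\alpha\rho^2}u_0$ and $e^{\beta\rho^2}e^{-\tau H}u_0$ lie in $L^2(M)$.
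\end{enumerate}
\end{theorem}

\begin{remark}
Some geometric hypothesis is necessary. Appendix \ref{app} exhibits a Cartan--Hadamard manifold and a real $V\in C_c^\infty(M)$ for which uniqueness fails for all $\alpha,\beta,T$. We do not know whether bounded curvature alone suffices. We also do not determine the optimal power of $\langle\rho\rangle$ in {\rm(i)}, or classify the solutions that appear at the endpoint when larger powers are allowed.
\end{remark}

\subsection{Motivations and outline of the proofs}

Hardy's proof pairs the solution with plane waves $e^{ikx\cdot e}$ and applies the Phragm\'en--Lindel\"of principle in $k$. A plane wave is the Fourier transform in $s$ of $\delta(s-x\cdot e)$, a solution of the wave equation supported in $\{|s|\le|x|\}$. This support property is what determines the constant. We construct substitutes for these waves in four steps.

\begin{enumerate}
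\item \textit{Pairing with growing eigenfunctions.} If $H\phi=z\phi$ and $\phi$ grows at most like $e^{A\rho^{4/3}}$, the pairing of $e^{-\tau H}u_0$ with $\phi$ is proportional to $e^{-\tau z}$. We justify this by passing through complex times. No decay at intermediate Schr\"odinger times is needed.

\item \textit{A Carleman estimate for $\partial_s^2+H$.} We prove an estimate on $\{|s|<\max(\rho,\delta)\}$ with a weight that grows like $\exp(\lambda(\rho^2-s^2)^{2/3})$. The weight equals $1$ on the light cone and is of lower order than $e^{\alpha(\rho^2-s^2)}$. For this reason nothing is lost at the endpoint.

\item \textit{Entire families of eigenfunctions.} By duality, we solve the wave equation with support in this region. After a Fourier transform in $s$, every eigenfunction from step (1) lies in an entire family to which Hardy's argument applies.

\item \textit{Completeness.} It follows that $u_0$ annihilates all these eigenfunctions. The resolvent applied to $u_0$ then extends weakly to a bounded entire function, and so $u_0=0$.
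\end{enumerate}

Several ingredients have precedents. Reduction of the free equation to one dimension by a Radon transform appears in \cite{PS,Br}. Generalized eigenfunctions and entire functions were used for discrete equations with time-independent potentials in \cite{JLMP}. Carleman weights depending on $|x|^2-s^2$ outside a light cone, including the power $\frac23$, are due to Alexakis, Schlue and Shao \cite{ASS,AS}; see \cite{JS} for curved backgrounds. The corresponding growth rate $\rho^{4/3}$ is Meshkov's \cite{Me}. We need a version that retains a flux term on the cone and covers the vertex, and we prove it in full.

\section{Preliminaries}

\subsection{Reduction to a weighted manifold}\label{sec:red}

For a smooth positive measure $\mu$ on $M$, put $L=\Div_\mu\nabla_g$. In case (A), take $\mu={\rm Vol}$ and $q=V$. In case (B), take $\dd\mu=\Theta^{-1}\dd{\rm Vol}=\dd x$ and $q=V-W$. Then $u\mapsto\Theta^{1/2}u$ is unitary from $L^2({\rm Vol})$ to $L^2(\mu)$, commutes with our weights, and satisfies $\Theta^{1/2}\Delta_g\Theta^{-1/2}=L+W$ as operators. Moreover $L\rho^2=\Div_\mu(2x\cdot\partial_x)=2n$. This is the conjugation familiar from Hadamard's parametrix.

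In both cases we may therefore work on $L^2=L^2(\mu)$ with
\begin{equation}\label{eq:setting}
H=-L+q,\qquad q\in L^\infty(M;\C),\qquad Lp\le C_0,
\end{equation}
where $C_0\ge0$ and
\[
p:=\tfrac14L\rho^2-\tfrac12=\tfrac12\rho L\rho .
\]
The function $p$ is smooth, and $p(o)=\frac{n-1}2$.

Since $M$ is complete, $-L$ is essentially self-adjoint on $C_c^\infty(M)$ \cite[Chapter 11]{Gr}. By bounded perturbation, $e^{-\tau H}$ is a strongly continuous semigroup on $\{\re\tau\ge0\}$. It is holomorphic in the interior, and $\|e^{-\tau H}\|\le e^{|\tau|\|q\|_\infty}$. As $C_c^\infty(M)$ is a core, the solutions of \eqref{eq:S} and \eqref{eq:heat} are $e^{-itH}u_0$ and $e^{-tH}u_0$.

We use the bilinear pairing $(u,\phi)=\int u\phi\,\dd\mu$, the Fourier transform $\widehat\chi(k)=\int e^{iks}\chi(s)\,\dd s$, and the space
\[
\cX=\big\{\phi:\ e^{-A\rho^{4/3}}\phi\in L^2\text{ for some }A>0\big\}.
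\]
Equations for elements of $\cX$ are understood in the sense of distributions.

\subsection{Some identities on $\R\times M$}

Give $\R_s\times M$ the Lorentzian metric $G=-\dd s^2+g$ and the measure $\dd s\,\dd\mu$. Let $\nabla$ and $\Div$ be the corresponding gradient and divergence, so that $\Box:=\Div\nabla=L-\partial_s^2$. Put
\[
\sigma=\rho^2-s^2,\qquad X=\tfrac12\nabla\sigma=\rho\partial_\rho+s\partial_s,\qquad B=X+p.
\]
Then
\begin{equation}\label{eq:X}
G(X,X)=\sigma,\qquad \Div X=2p+2,\qquad \tfrac12\Hess\sigma=G+Q,
\end{equation}
where $Q=\frac12\Hess_g\rho^2-g\ge0$ by the Hessian comparison theorem.

On $\Omega=\{\sigma>0\}$ put $r=\sqrt\sigma$. For a function $a(r)$, write $\dot a=ra'(r)=Xa$.

\begin{lemma}\label{lem:id}
Let $f$ be real and smooth, and let $Y=Bf\,\nabla f-\frac12G(\nabla f,\nabla f)X-\frac12f^2\nabla p$. Then
\begin{equation}\label{eq:I}
\Div Y=Bf\,\Box f+Q(\nabla f,\nabla f)-\tfrac12(Lp)f^2.
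\end{equation}
On $\Omega$ we also have
\begin{equation}\label{eq:II}
\Div\big(a\,r^{-2}f^2X\big)=r^{-2}\big(2a\,fBf+\dot af^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Gamma=G(\nabla f,\nabla f)$. By \eqref{eq:X},
\begin{align*}
\Div(Xf\,\nabla f)&=Xf\,\Box f+\Gamma+Q(\nabla f,\nabla f)+\tfrac12X\Gamma,\\
\Div(pf\,\nabla f)&=pf\,\Box f+p\Gamma+fG(\nabla p,\nabla f),\\
\Div(\tfrac12\Gamma X)&=\tfrac12X\Gamma+(p+1)\Gamma,\\
\Div(\tfrac12f^2\nabla p)&=fG(\nabla p,\nabla f)+\tfrac12(Lp)f^2.
\end{align*}
These combine to give \eqref{eq:I}. Identity \eqref{eq:II} follows from $Xr=r$ and $\Div X=2p+2$.
\end{proof}

Denote the traces on the two halves of the light cone by $f_\pm(x)=f(\pm\rho(x),x)$, so that $(Xf)_\pm=\rho\partial_\rho f_\pm$. Put $\dd\nu=\rho^{-1}\dd\mu$, which is locally finite because $n\ge2$. If $v,w$ are smooth and $(vw)_\pm$ has compact support, then
\begin{equation}\label{eq:III}
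\int_M(vBw+wBv)_\pm\,\dd\nu=\int_M\Div_\mu\big((vw)_\pm\partial_\rho\big)\,\dd\mu=0.
\end{equation}
Here we used that the flux through $\{\rho=\varepsilon\}$ is $O(\varepsilon^{n-1})$.

\subsection{A Phragm\'en--Lindel\"of lemma}

Put
\[
a_0=\frac1{8\alpha},\qquad a_1=\frac1{8\beta},\qquad c_0=-a_0,\qquad c_1=\tau-a_1.
\]
Expanding the square shows that \eqref{eq:cond} is equivalent to
\begin{equation}\label{eq:discs}
|c_1-c_0|\ge a_0+a_1.
\end{equation}
That is, the open discs with centres $c_j$ and radii $a_j$ are disjoint. The next lemma is Hardy's classical argument in the form we need.

\begin{lemma}\label{lem:PL}
Assume \eqref{eq:cond}. Let $\fb:\R\to[0,\infty)$ be bounded and integrable. Let $\Psi$ be entire, and suppose that for all $k\in\C$
\[
|\Psi(k)|\le\langle k\rangle\,\fb(\im k)\,e^{(\im k)^2/4\alpha},\qquad
|e^{-\tau k^2}\Psi(k)|\le\langle k\rangle\,\fb(\im k)\,e^{(\im k)^2/4\beta},
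\]
where $\langle k\rangle=(1+|k|^2)^{1/2}$. Then $\Psi\equiv0$.
\end{lemma}

\begin{proof}
Since $2(\im k)^2=|k|^2-\re k^2$, the hypotheses say that
\[
|\Psi(k)|\le\langle k\rangle\,\fb(\im k)\exp\big(a_j|k|^2+\re(c_jk^2)\big),\qquad j=0,1.
\]
By \eqref{eq:discs}, we can write $c_1-c_0=(a_0+a)e^{2i\vartheta}$ with $a\ge a_1$. Put $c=c_0+a_0e^{2i\vartheta}$, $\zeta=\xi+i\eta=e^{i\vartheta}k$ and $\Psi_*(\zeta)=e^{-ck^2}\Psi(k)$. Then
\begin{equation}\label{eq:star}
|\Psi_*(\zeta)|\le\langle\zeta\rangle\,\fb\big(\im(e^{-i\vartheta}\zeta)\big)\min\big(e^{2a_0\eta^2},e^{2a\xi^2}\big).
\end{equation}

In the first quadrant, consider $e^{i\varepsilon\zeta^2}\Psi_*(\zeta)/(\zeta+1+i)$ with $\varepsilon>0$. This function is bounded by $\sup\fb$ on the sector $0\le\eta\le\varepsilon\xi/a_0$ and on the imaginary axis. The remaining sector has opening less than $\pi/2$, and the function has order at most two. The Phragm\'en--Lindel\"of principle gives the same bound there.

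Let $\varepsilon\to0$ and argue in the same way in the other quadrants. We get $|\Psi_*|\le C\langle\zeta\rangle$, so $\Psi_*$ is a polynomial. On at least one coordinate axis, $\im(e^{-i\vartheta}\zeta)$ is a nonconstant linear function. By \eqref{eq:star}, $\Psi_*/\langle\zeta\rangle$ is integrable along that axis. Hence $\Psi_*=0$.
\end{proof}

\section{Weighted estimates for the Ginzburg--Landau flow}

\subsection{Gaussian decay at complex times}

The following bound is of Davies--Gaffney type; compare \cite{Da,CS}.

\begin{lemma}\label{lem:DG}
For $\re\tau>0$ and $\gamma,R>0$,
\[
\|e^{-\tau H}u\|_{L^2(\rho>R)}\le e^{|\tau|\|q\|_\infty}
\exp\Big(-\frac{R^2}{\gamma^{-1}+4|\tau|^2/\re\tau}\Big)\|e^{\gamma\rho^2}u\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Write $\tau=|\tau|e^{i\vartheta}$. Put $U(t)=e^{-te^{i\vartheta}H}u$ and $\xi=\kappa\min(\rho,R)$ with $\kappa>0$. For $t>0$, integration by parts gives
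\begin{align*}
\frac12\frac{\dd}{\dd t}\|e^\xi U\|^2
&\le\int e^{2\xi}\Big(-\cos\vartheta\,|\nabla_gU|^2+2\kappa|U||\nabla_gU|+\|q\|_\infty|U|^2\Big)\dd\mu\\
&\le\Big(\frac{\kappa^2}{\cos\vartheta}+\|q\|_\infty\Big)\|e^\xi U\|^2.
\end{align*}
Also $\xi\le\gamma\rho^2+\kappa^2/4\gamma$. Therefore
\[
\|e^{-\tau H}u\|_{L^2(\rho>R)}\le\exp\Big(-\kappa R+\kappa^2\Big(\frac1{4\gamma}+\frac{|\tau|^2}{\re\tau}\Big)+|\tau|\|q\|_\infty\Big)\|e^{\gamma\rho^2}u\|.
\]
It remains to minimize in $\kappa$.
\end{proof}

\subsection{Pairing with growing eigenfunctions}

\begin{lemma}\label{lem:pair}
Let $\re\tau\ge0$ and $u_1=e^{-\tau H}u_0$. Suppose that $e^{\gamma\rho^2}u_0,\,e^{\gamma\rho^2}u_1\in L^2$ for some $\gamma>0$. If $\phi\in\cX$ and $H\phi=z\phi$ with $z\in\C$, then
\[
(u_1,\phi)=e^{-\tau z}(u_0,\phi).
\]
\end{lemma}

\begin{proof}
Put $U(t)=e^{-tH}u_0$ for complex $t$ with $\re t>0$. By Lemma \ref{lem:DG} and Cauchy's formula, $U$ and $U'=-HU$ are $O(e^{-cR^2})$ in $L^2(\rho>R)$, locally uniformly in $t$. On the other hand, $\|\phi\|_{L^2(\rho<R)}=O(e^{AR^{4/3}})$. Hence $J(t)=(U(t),\phi)$ is holomorphic, and $J'=-(HU,\phi)$.

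Both $U(t)$ and $\phi$ belong to $H^2_{\rm loc}$. With $\chi_R=\min(1,(R+1-\rho)_+)$, we have
\[
\int\chi_R\,(\phi\,HU-U\,H\phi)\,\dd\mu=\int\langle\nabla_g\chi_R,\ \phi\nabla_gU-U\nabla_g\phi\rangle_g\,\dd\mu.
\]
Caccioppoli's inequality, with a cutoff depending only on $\rho$, gives
\[
\|\nabla_gf\|_{L^2(R<\rho<R+1)}\le C\big\||f|+|Lf|\big\|_{L^2(R-1<\rho<R+2)},
\]
with $C$ independent of $R$. Applying this to $U$ and $\phi$ shows that the right side of the previous identity is $O(e^{-cR^2+CR^{4/3}})$. Thus $J'=-zJ$, and $J(\tau+\varepsilon)=e^{-\tau z}J(\varepsilon)$ for $\varepsilon>0$.

As $\varepsilon\downarrow0$, we have $U(\varepsilon)=e^{-\varepsilon H}u_0\to u_0$ and $U(\tau+\varepsilon)=e^{-\varepsilon H}u_1\to u_1$ in $L^2$. By Lemma \ref{lem:DG}, their tails are $O(e^{-cR^2})$ uniformly in $\varepsilon\le1$. So we may pass to the limit.
\end{proof}

\section{Carleman estimates for the wave operator}

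Let $P=\partial_s^2+H=-\Box+q$. Fix $\delta\in(0,1]$ so small that $4\delta^2\|q\|_\infty\le1$ and $p\ge\frac14$ on $\{\rho\le\delta\}$. Put
\[
\cD=\{(s,x):|s|<\max(\rho(x),\delta)\}.
\]
Up to a null set, $\cD$ is the union of $\Omega$ and the two small cones $K_\pm=\{\rho<\pm s<\delta\}$. For $\lambda\ge1$ define
\[
\psi=\lambda\big(r+\tfrac34r^{4/3}\big),\qquad
\omega=\begin{cases}(1+r^{1/3})\,e^{\psi}&\text{on }\Omega,\\ 1&\text{elsewhere.}\end{cases}
\]

\begin{theorem}[Carleman estimate]\label{thm:Carl}
There is $\lambda_0$ such that, for every $\lambda\ge\lambda_0$ and every $v\in C_c^\infty(\R\times M)$,
\[
\|\omega v\|_{L^2(\cD)}\le C\|\omega Pv\|_{L^2(\cD)},
\]
with $C$ independent of $v$.
\end{theorem}

The function $v$ is not required to vanish on $\partial\cD$. The estimates outside and inside the cone are linked by the flux
\[
\cF(v)=\sum_\pm\int_M|(Bv)_\pm|^2\,\dd\nu.
\]

\subsection{The exterior of the cone}

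\begin{lemma}\label{lem:ext}
If $\lambda\ge1$ and $\lambda^2\ge2C_0$, then every $v\in C_c^\infty(\R\times M)$ satisfies
\[
\frac{\lambda^2}2\|\omega v\|^2_{L^2(\Omega)}+\cF(v)\le\frac2\lambda\|\omega\Box v\|^2_{L^2(\Omega)}.
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is real. On $\Omega$, put
\[
f=e^\psi v,\qquad h=e^\psi\Box v,\qquad \ell=1+r^{1/3},\qquad \theta=\dot\psi=\lambda r\ell.
\]
We have $\nabla\psi=\theta r^{-2}X$. By \eqref{eq:X}, $G(\nabla\psi,\nabla\psi)=\theta^2r^{-2}$ and $\Box\psi=r^{-2}(\dot\theta+2p\theta)$. Hence
\[
h=\Box f-2\theta r^{-2}Bf+r^{-2}(\theta^2-\dot\theta)f.
\]
Let $Y$ be as in Lemma \ref{lem:id}, and put $Z=Y+\frac12(\theta^2+\dot\theta)r^{-2}f^2X$. Identities \eqref{eq:I} and \eqref{eq:II} give
\begin{equation}\label{eq:virial}
\begin{aligned}
\Div Z-h\,Bf={}&Q(\nabla f,\nabla f)-\tfrac12(Lp)f^2\\
&+r^{-2}\Big[2\theta(Bf)^2+2\dot\theta\,fBf+\big(\theta\dot\theta+\tfrac12\ddot\theta\big)f^2\Big].
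\end{aligned}
\end{equation}

Since $\theta=\lambda(r+r^{4/3})$, we have
\[
\theta\le\dot\theta\le\tfrac43\theta,\qquad \theta\ddot\theta-\dot\theta^2=\tfrac19\lambda^2r^{7/3}\ge0.
\]
Put $\kappa=\dot\theta/2\theta$, so that $0<\kappa\le1$. Completing the square shows that the bracket in \eqref{eq:virial} is at least $2\theta(Bf+\kappa f)^2+\theta^2f^2$. Using $Q\ge0$ and $Lp\le C_0\le\lambda^2/2$, we obtain
\[
\Div Z-h\,Bf\ge\frac{2\lambda\ell}r(Bf+\kappa f)^2+\frac34\lambda^2\ell^2f^2.
\]
On the other hand,
\[
|h\,Bf|\le\frac{2\lambda\ell}r(Bf+\kappa f)^2+\frac r{8\lambda\ell}h^2+\frac14\lambda^2\ell^2f^2+\frac{h^2}{\lambda^2\ell^2}.
\]
As $r\le\ell^3$ and $\ell\ge1$, these two inequalities give
\begin{equation}\label{eq:pointwise}
\frac{\lambda^2}2\,\omega^2v^2\le\Div Z+\frac2\lambda\,\omega^2(\Box v)^2\qquad\text{on }\Omega.
\end{equation}

It remains to integrate $\Div Z$. By the divergence theorem,
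\[
\int_{\{r>\varepsilon\}}\Div Z\,\dd s\,\dd\mu
=-\sum_\pm\int_{\{\rho>\varepsilon\}}G(Z,X)\big(\pm\sqrt{\rho^2-\varepsilon^2},x\big)\frac{\dd\mu}{\sqrt{\rho^2-\varepsilon^2}}.
\]
Here
\[
G(Z,X)=Bf\,Xf-\tfrac12r^2G(\nabla f,\nabla f)-\tfrac12f^2Xp+\tfrac12(\theta^2+\dot\theta)f^2.
\]
We have $Xf=e^\psi(Xv+\theta v)$ and
\[
r^2G(\nabla f,\nabla f)=e^{2\psi}\big(r^2G(\nabla v,\nabla v)+2\theta vXv+\theta^2v^2\big).
\]
Therefore $G(Z,X)=Bv\,Xv-\frac12v^2Xp+O(r)$ as $r\to0$, uniformly on the support of $v$.

In polar coordinates, $\dd\mu=j\,\dd\rho\,\dd y$ with $j=O(\rho^{n-1})$ near $o$. In the variable $|s|=\sqrt{\rho^2-\varepsilon^2}$, the boundary measure is $j\rho^{-1}\dd|s|\,\dd y$. Its density is locally bounded, uniformly in $\varepsilon$, because $n\ge2$. By dominated convergence,
\[
\lim_{\varepsilon\to0}\int_{\{r>\varepsilon\}}\Div Z\,\dd s\,\dd\mu=-\sum_\pm\int_M\big(Bv\,Xv-\tfrac12v^2Xp\big)_\pm\dd\nu.
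\]
Taking $w=pv$ in \eqref{eq:III} gives $-\frac12\int(v^2Xp)_\pm\dd\nu=\int(pvBv)_\pm\dd\nu$. So the limit equals $-\cF(v)$, and the lemma follows from \eqref{eq:pointwise}.
\end{proof}

\subsection{The vertex}

\begin{lemma}\label{lem:int}
Every $v\in C_c^\infty(\R\times M)$ satisfies
\[
\|v\|_{L^2(K_\pm)}\le2\delta^2\|\Box v\|_{L^2(K_\pm)}+16\delta\,\cF(v)^{1/2}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $K_+$ and real $v$. Unmarked norms are those of $L^2(K_+)$. Let $F\in C_c^\infty(K_+)$ be real. Let $w$ be the smooth solution of $\Box w=F$ that vanishes for $s\ge\delta$.

The energy $\mathcal E(s)=\int_{\{\rho<s\}}(w_s^2+|\nabla_gw|^2)\,\dd\mu$ satisfies $\mathcal E(\delta)=0$ and
\[
\mathcal E'(s)=\int_{\{\rho=s\}}\big(w_s^2+|\nabla_gw|^2+2w_s\partial_\rho w\big)\,\dd S_\mu-2\int_{\{\rho<s\}}Fw_s\,\dd\mu.
\]
The first integrand is at least $(w_s+\partial_\rho w)^2=(\partial_\rho w_+)^2$. Hence, for $0<s<\delta$,
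\[
\mathcal E(s)+\int_{\{s<\rho<\delta\}}(\partial_\rho w_+)^2\,\dd\mu\le2\|F\|\,\|w_s\|.
\]
Integrating in $s$ gives $\|w_s\|\le2\delta\|F\|$. Consequently
\[
\|w\|\le\delta\|w_s\|\le2\delta^2\|F\|,\qquad \|\partial_\rho w_+\|_{L^2(\mu)}\le2\delta^{1/2}\|F\|.
\]
The trace $w_+$ is supported in $\{\rho\le\delta\}$, where $p\ge\frac14$. Thus \eqref{eq:III}, with both functions equal to $w$, gives
\[
\tfrac14\|w_+\|^2_{L^2(\nu)}\le\int pw_+^2\,\dd\nu=-\int w_+\partial_\rho w_+\,\dd\mu\le\delta^{1/2}\|w_+\|_{L^2(\nu)}\|\partial_\rho w_+\|_{L^2(\mu)}.
\]
It follows that $\|w_+\|_{L^2(\nu)}\le8\delta\|F\|$.

Finally, Green's formula on $\{s>\rho\}$ and \eqref{eq:III} give
\[
\int_{K_+}(vF-w\Box v)\,\dd s\,\dd\mu=\int_M(vBw-wBv)_+\,\dd\nu=-2\int_M(wBv)_+\,\dd\nu.
\]
Hence $\big|\int vF\big|\le\big(2\delta^2\|\Box v\|+16\delta\,\cF(v)^{1/2}\big)\|F\|$. Take the supremum over $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Carl}]
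Substitute $\Box v=qv-Pv$ in Lemma \ref{lem:ext}. If also $\lambda^3\ge16\|q\|_\infty^2$, the potential is absorbed, and
\[
\frac{\lambda^2}4\|\omega v\|_{L^2(\Omega)}^2+\cF(v)\le\frac4\lambda\|\omega Pv\|^2_{L^2(\Omega)}.
\]
Since $2\delta^2\|q\|_\infty\le\frac12$, Lemma \ref{lem:int} gives in the same way
\[
\|v\|_{L^2(K_\pm)}\le4\delta^2\|Pv\|_{L^2(K_\pm)}+32\delta\,\cF(v)^{1/2}.
\]
Together these prove the theorem.
\end{proof}

\subsection{An entire right inverse}

\begin{proposition}\label{prop:E}
Let $\phi\in\cX$ and $\chi\in C_c^\infty(-\delta,\delta)$. There are functions $E(k)\in\cX$, $k\in\C$, such that
\begin{equation}\label{eq:E}
(H-k^2)E(k)=\widehat\chi(k)\,\phi,
\end{equation}
and such that the following holds. Whenever $\gamma>0$ and $\langle\rho\rangle^{-1/2}e^{\gamma\rho^2}u\in L^2$, the function $k\mapsto(u,E(k))$ is entire, and
\begin{equation}\label{eq:Ebound}
|(u,E(k))|\le\fb(\im k)\,e^{(\im k)^2/4\gamma}
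\end{equation}
for some bounded integrable function $\fb$. Moreover $\sup\fb\le C\|\chi\|_{L^2}$, where $C$ depends on $\phi,u,\gamma$ but not on $\chi$.
\end{proposition}

\begin{proof}
Put $F=\chi(s)\phi(x)$, which vanishes outside $\cD$. For $|s|<\delta$ we have $\omega\ge\exp\big(\frac34\lambda(\rho^{4/3}-\delta^{4/3})\big)$. So we can fix $\lambda\ge\lambda_0$, depending on $\phi$, such that $\|F/\omega\|_{L^2(\cD)}\le C\|\chi\|_{L^2}$.

By Theorem \ref{thm:Carl}, the linear functional
\[
\omega Pv|_{\cD}\longmapsto\int Fv\,\dd s\,\dd\mu,\qquad v\in C_c^\infty(\R\times M),
\]
is well defined, and it is bounded for the $L^2(\cD)$ norm. The Hahn--Banach and Riesz theorems provide a function $w$, vanishing outside $\cD$, such that
\[
\|w/\omega\|_{L^2(\cD)}\le C\|\chi\|_{L^2},\qquad \int w\,Pv=\int Fv\quad\text{for all }v\in C_c^\infty(\R\times M).
\]
Thus $Pw=F$ on the whole of $\R\times M$. Define
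\[
E(k)(x)=\int_\R e^{iks}w(s,x)\,\dd s.
\]
The integral extends only over $|s|<\max(\rho,\delta)$, where $\omega\le Ce^{C\rho^{4/3}}$. By Cauchy--Schwarz, $E(k)\in\cX$. To get \eqref{eq:E}, test $Pw=F$ against $e^{iks}\zeta(s)\varphi(x)$. Here $\varphi\in C_c^\infty(M)$, and $\zeta\in C_c^\infty(\R)$ equals $1$ on an interval so large that the derivatives of $\zeta$ do not contribute.

On $\cD$ we have $\sigma\ge-\delta^2$, and $\log\omega=o(\sigma)$ as $\sigma\to\infty$. Hence $\omega^2e^{-2\gamma\sigma}\le Ce^{-\gamma\sigma}$ on $\cD$. Since $\sigma\ge\rho(\rho-|s|)$ on $\Omega$, it follows that
\[
\int_{|s|<\max(\rho,\delta)}\omega^2e^{-2\gamma\sigma}\,\dd s\le C\langle\rho\rangle^{-1}.
\]
Put $f(s)=\int|u\,w(s,\cdot)|\,\dd\mu$. Writing $s^2=\rho^2-\sigma$ and using Cauchy--Schwarz, we find
\begin{align*}
\int_\R e^{\gamma s^2}f(s)\,\dd s
&=\int_{\cD}\big|e^{\gamma\rho^2}u\big|\;\omega e^{-\gamma\sigma}\;\frac{|w|}\omega\,\dd s\,\dd\mu\\
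&\le C\big\|\langle\rho\rangle^{-1/2}e^{\gamma\rho^2}u\big\|_{L^2}\|\chi\|_{L^2}.
\end{align*}
By Fubini's theorem, $(u,E(k))$ is entire. With $b=\im k$,
\[
|(u,E(k))|\le\int e^{-bs}f(s)\,\dd s=e^{b^2/4\gamma}\int e^{-\gamma(s+b/2\gamma)^2}\,e^{\gamma s^2}f(s)\,\dd s.
\]
The last integral is a bounded integrable function of $b$, and we take it as $\fb(b)$.
\end{proof}

\section{Proof of Theorem \ref{thm3} for complex times}

We work in the setting of Section \ref{sec:red}.

\subsection{Proof of (i)}

Put $u_1=e^{-\tau H}u_0$.

\medskip
\noindent\textit{Step 1: if $\phi\in\cX$ and $H\phi=k_0^2\phi$ with $k_0\in\C$, then $(u_0,\phi)=0$.}

Choose $\eta\in C_c^\infty(-\delta,\delta)$ with $\widehat\eta(k_0)=1$. Put $\chi=i\eta'+k_0\eta$, so that $\widehat\chi(k)=(k+k_0)\widehat\eta(k)$. Let $E(k)$ be given by Proposition \ref{prop:E}, and define
\[
\Phi(k)=\widehat\eta(k)\,\phi+(k-k_0)E(k)\in\cX.
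\]
Then $\Phi(k_0)=\phi$, and
\[
(H-k^2)\Phi(k)=(k_0^2-k^2)\widehat\eta(k)\phi+(k-k_0)\widehat\chi(k)\phi=0.
\]
The function $\Psi(k)=(u_0,\Phi(k))$ is entire. By Lemma \ref{lem:pair},
\[
e^{-\tau k^2}\Psi(k)=(u_1,\Phi(k)).
\]
Apply \eqref{eq:Ebound} with $(u,\gamma)=(u_0,\alpha)$ and with $(u,\gamma)=(u_1,\beta)$. Note also that $|\widehat\eta(k)|\le Ce^{\delta|\im k|}$, and that $e^{\delta|b|-b^2/4\gamma}$ is bounded and integrable in $b$. Thus $\Psi$ satisfies the hypotheses of Lemma \ref{lem:PL}. So $\Psi\equiv0$, and $(u_0,\phi)=\Psi(k_0)=0$.

\medskip
\noindent\textit{Step 2: $u_0=0$.}

Let $\phi\in L^2$ be arbitrary, and put $A=(1+\|q\|_\infty)^{1/2}$. For real $t$ we have $|t^2-k^2|\ge(\im k)^2$. A Neumann series therefore shows that, for $|\im k|\ge A$, the operator $H-k^2$ is invertible and
\[
\|(H-k^2)^{-1}\|\le\big((\im k)^2-\|q\|_\infty\big)^{-1}\le1.
\]
Define
\[
m(k)=\big(u_0,(H-k^2)^{-1}\phi\big),\qquad |\im k|\ge A.
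\]
This function is bounded, and it tends to zero as $|\im k|\to\infty$.

Fix $\chi\in C_c^\infty(-\delta,\delta)$ with $\chi\ge0$ and $\int\chi=1$. For $a\in\R$, let $E_a(k)$ be the family given by Proposition \ref{prop:E} for $\phi$ and $e^{-ias}\chi(s)$. If $|\im k|\ge A$, then
\[
E_a(k)-\widehat\chi(k-a)(H-k^2)^{-1}\phi
\]
belongs to $\cX$ and is annihilated by $H-k^2$. By Step 1,
\begin{equation}\label{eq:m}
\widehat\chi(k-a)\,m(k)=(u_0,E_a(k)).
\end{equation}
The case $a=0$ extends $m$ meromorphically to $\C$. Identity \eqref{eq:m} then holds on $\C$ for every real $a$.

Given $k=a+ib$ with $|b|\le A$, use \eqref{eq:m} with this value of $a$. We have $\widehat\chi(ib)\ge e^{-\delta A}$, so $k$ is not a pole of $m$. The norm $\|e^{-ias}\chi\|_{L^2}$ does not depend on $a$, so \eqref{eq:Ebound} gives
\[
|m(k)|\le Ce^{\delta A+A^2/4\alpha},
\]
with $C$ independent of $k$. Thus $m$ is entire and bounded, and Liouville's theorem gives $m\equiv0$.

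As $\phi$ was arbitrary, $u_0$ annihilates the range of $(H+A^2)^{-1}$. This range is dense in $L^2$, so $u_0=0$. \qed

\subsection{Proof of (ii)}

If \eqref{eq:discs} fails, there is $c\in\C$ with $|c-c_0|<a_0$ and $|c-c_1|<a_1$. For $\tau_0=-c$, these inequalities read
\[
\re\frac1{4\tau_0}>\alpha,\qquad \re\frac1{4(\tau_0+\tau)}>\beta.
\]
Take a nonzero $\varphi\in C_c^\infty(M)$ and put $u_0=e^{-\tau_0H}\varphi$.

Lemma \ref{lem:DG} applies to $\varphi$ with every $\gamma>0$. Summing over the shells $\{R<\rho\le R+1\}$, we see that $e^{a\rho^2}e^{-tH}\varphi\in L^2$ whenever $0<a<\re\frac1{4t}$. The choices $t=\tau_0$ and $t=\tau_0+\tau$ give the required decay.

If $u_0$ were zero, then $e^{-tH}\varphi$ would vanish for $\re t>\re\tau_0$. By analyticity it would vanish for all $\re t>0$, and then $\varphi=0$. So $u_0\neq0$. \qed

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

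We prove both theorems on any manifold satisfying Assumption \ref{assum}. This includes $\mathbb H^n$ and $\R^n$, and it completes the proof of Theorem \ref{thm3}.

\subsection{Proof of Theorem \ref{thm1}}

For $\tau=iT$, condition \eqref{eq:cond} is $16\alpha\beta T^2\ge1$. Apply (i) and (ii). \qed

\subsection{Proof of Theorem \ref{thm2}}

For $\tau=T$, condition \eqref{eq:cond} is $(4\beta T-1)(4\alpha T+1)\ge0$. This gives the first assertion.

Now suppose that $4\beta T>1$, $u_0\in L^2$ and $e^{\beta\rho^2}u(T)\in L^2$. The $L^2$-valued functions
\[
t\longmapsto\mathbf 1_{\{\rho>R\}}e^{-tH}u_0
\]
are holomorphic on $\{\re t>0,\ |t|<4T\}$, and bounded there uniformly in $R$. By Lemma \ref{lem:DG} applied to $u(T)$, they are $O(e^{-cR^2})$ on the disc $|t-2T|\le T/2$. The two-constants theorem gives $\|u(\varepsilon)\|_{L^2(\rho>R)}\le Ce^{-c_\varepsilon R^2}$, with $c_\varepsilon>0$, for each $\varepsilon\in(0,T)$.

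Thus $u(\varepsilon)$ has some Gaussian decay. When $4\beta(T-\varepsilon)\ge1$, the first assertion on $[\varepsilon,T]$ gives $u(\varepsilon)=0$. Letting $\varepsilon\to0$, we get $u_0=0$. \qed

\appendix
\section{The geometric assumption}\label{app}

\subsection{Verification of Example \ref{ex}}

We have
\[
W=\tfrac14|\nabla_g\log\Theta|^2-\tfrac12\Delta_g\log\Theta.
\]
Since $W$ is smooth, only large $\rho$ matters.

(1) On $\R^n$, $\Theta=1$. For the other metrics, which include $\mathbb H^n$ as the case $\Lambda=0$,
\[
\log\Theta=(n-1)\log\frac{\sinh\rho}\rho+\frac12\log\det\big(I+g_{\mathbb S^{n-1}}^{-1}\Lambda\big).
\]
For large $\rho$, this function has bounded first and second derivatives in polar coordinates. The inverse metric and the coefficients of $\Delta_g$ are bounded in these coordinates as well. Hence $W$ is bounded.

(2) We work on $\{\rho\ge1\}$, and $\nabla$ now denotes the connection of $g$. Put $N=\nabla\rho$ and $S=\nabla^2\rho$. Then $SN=0$, and the comparison theorems give $a\le S\le C$ on $N^\perp$. For a covariant $j$-tensor $\mathsf T$, define
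\[
(S\cdot\mathsf T)(Y_1,\dots,Y_j)=\sum_i\mathsf T(Y_1,\dots,SY_i,\dots,Y_j).
\]

We claim that $\mathsf T$ is bounded if both $\nabla_N\mathsf T+S\cdot\mathsf T$ and $\mathsf T(N,\dots,N)$ are bounded. Let $\mathsf T'$ be the component of $\mathsf T$ orthogonal to $\dd\rho^{\otimes j}$. The tensor $\dd\rho^{\otimes j}$ is annihilated by $\nabla_N$ and by $S\,\cdot$, and the symmetric operator $S\,\cdot$ is at least $a$ on its orthogonal complement. Hence
\[
\tfrac12N|\mathsf T'|^2\le C|\mathsf T'|-a|\mathsf T'|^2.
\]
Integrating along radial geodesics from the compact sphere $\{\rho=1\}$ proves the claim.

Differentiate $|\nabla\rho|^2=1$ three and four times, and commute derivatives. Writing $*$ for contractions, we get
\begin{align*}
(\nabla_N+S\,\cdot)\nabla^3\rho&=\nabla{\rm Rm}*N*N+{\rm Rm}*S*N,\\
(\nabla_N+S\,\cdot)\nabla^4\rho&=\nabla^3\rho*\nabla^3\rho+\sum_{\substack{i+j+l=4\\ j,l\ge1}}\nabla^i{\rm Rm}*\nabla^j\rho*\nabla^l\rho.
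\end{align*}
Also $\nabla^j\rho(N,\dots,N)=N^j\rho=0$ for $j\ge2$. The claim shows in turn that $\nabla^3\rho$ and $\nabla^4\rho$ are bounded.

Now put $f=\log\Theta$. Then $Nf=\Delta_g\rho-(n-1)/\rho$ is bounded together with its first two derivatives, and
\begin{align*}
(\nabla_N+S\,\cdot)\nabla f&=\nabla(Nf),\\
(\nabla_N+S\,\cdot)\nabla^2f&=\nabla^2(Nf)+\nabla^3\rho*\nabla f+{\rm Rm}*N*\nabla f.
\end{align*}
The radial components $Nf$ and $N^2f$ are bounded. Two more applications of the claim bound $\nabla f$ and $\nabla^2f$, and hence $W$.

\subsection{A manifold on which uniqueness fails}

Give $\R^n$ the metric $\dd\rho^2+f(\rho)^2g_{\mathbb S^{n-1}}$ with $f=\rho e^{\rho^4}$. Since $f''\ge0$ and $f'\ge1$, this is a Cartan--Hadamard manifold. The function
\[
\phi(\rho)=\int_\rho^\infty f(t)^{1-n}\,\dd t
\]
is harmonic on $\{\rho\ge1\}$ and satisfies $\phi\le Cf^{1-n}$ there. Extend it to a smooth positive function on $M$, and put $V=\Delta_g\phi/\phi$. Then $V$ is real, smooth and compactly supported, and $\phi$ is a stationary solution of both \eqref{eq:S} and \eqref{eq:heat}. For every $\gamma>0$,
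\[
\int_{\{\rho\ge1\}}e^{2\gamma\rho^2}\phi^2\,\dd{\rm Vol}\le C\int_1^\infty e^{2\gamma\rho^2}f^{1-n}\,\dd\rho<\infty.
\]
Thus \eqref{eq:decay} holds for all $\alpha,\beta,T$.

\end{document}
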